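# There is no universal cork for diffeomorphisms of 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that no finite list of contractible 4-manifolds supports all exotic diffeomorphisms of closed simply connected 4-manifolds, even if the embeddings vary and products are allowed. No finite list of exotic diffeomorphisms of compact simply connected 4-manifolds generates them either. Both statements remain true after adding all Dehn twists along Seifert rational homology spheres.

## 1. Introduction

Manifolds are smooth and oriented, and diffeomorphisms preserve orientation. For a closed simply connected 4-manifold $M$, the *Torelli group* $T(M)\subset\pi_0\mathrm{Diff}(M)$ consists of the classes acting trivially on homology. These are exactly the classes topologically isotopic to the identity, so the nontrivial ones are the exotic diffeomorphisms. A class is *supported in* $W\subset M$ if it has a representative with support in the interior of $W$.

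Krushkal, Mukherjee, Powell and Warren proved a cork theorem for diffeomorphisms: a class that becomes trivial in $M\#(S^2\times S^2)$ is supported in a compact contractible submanifold [KMPW]. This raises the analogue of Akbulut's universal cork question.

**Question.** Is there a compact contractible 4-manifold $C$ such that every exotic diffeomorphism of a closed simply connected 4-manifold is supported in some embedded copy of $C$? Is this true at least for those that have a contractible support?

### Previous results

For smooth structures, Tange [Ta] showed that regluing one embedded cork produces only finitely many mod 2 Ozsváth–Szabó invariants. Yasui [Ya] obtained non-existence results for more general submanifolds. Ladu [La1] showed that the Akbulut cork is not universal, and that no cork is universal for manifolds with boundary.

For diffeomorphisms, the best results I know are due to Konno and Mallick [KoM]. They show that:

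- certain infinitely generated subgroups of Torelli groups do not localize to any one embedded rational homology ball;
- no compact manifold is universal if a single embedding must support the whole group;
- no contractible manifold *with Seifert fibered boundary* is universal;
- under additional hypotheses, many exotic diffeomorphisms are not Dehn twists along homology spheres.

We use the manifolds
$$M_n=2\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2 .$$
Baraglia and Tomlin [BT] proved that $T(M_n)$ surjects onto $\mathbb Z^\infty=\bigoplus_{\mathbb N}\mathbb Z$ for $n\ge10$.

### New results

A *model* is a pair $(P,g)$, where $P$ is a compact simply connected 4-manifold and $g$ is a diffeomorphism of $P$ that is the identity near $\partial P$ and is topologically isotopic to the identity rel $\partial P$. Any embedding $P\hookrightarrow M$, of either orientation, gives an element of $T(M)$ on extending by the identity. We call this element an *implant* of the model.

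A *Seifert sphere* will mean a rational homology 3-sphere with a fixed-point-free circle action. If $Y\subset M$ is a Seifert sphere, the *Dehn twist* along $Y$ is given on a collar $Y\times[0,1]$ by $(y,t)\mapsto(e^{2\pi i t}y,t)$, smoothed at the ends. It lies in $T(M)$, because the complement of the collar carries $H_2(M;\mathbb Q)$. Such twists are a major source of exotic diffeomorphisms [KMT].

**Theorem A.** Fix a finite set $\mathcal P$ of models and a finite set $\mathcal Y$ of rational homology 3-spheres. Let $G_n\subset T(M_n)$ be the normal subgroup generated by:

1. all implants of members of $\mathcal P$;
2. all Torelli classes supported in a compact codimension-zero submanifold $W$ with $b^+(W)=0$ whose boundary is a Seifert sphere or belongs, up to orientation, to $\mathcal Y$;
3. all Dehn twists along Seifert spheres.

For all sufficiently large $n$, the group $T(M_n)/G_n$ surjects onto $\mathbb Z^\infty$. Moreover, some class supported in a compact contractible submanifold has infinite order in $T(M_n)/G_n$. If $\mathcal P$ and $\mathcal Y$ are empty, then $n\ge19$ suffices.

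**Corollary B.** Both parts of the Question have a negative answer. Given compact contractible $C_1,\dots,C_r$, for all large $n$ there is an exotic diffeomorphism of $M_n$ that has a contractible support but is not a product of classes supported in embedded copies of the $C_i$.

**Corollary C.** For $n\ge19$, Dehn twists along Seifert spheres generate a subgroup of infinite index in $T(M_n)$.

Corollary B is the case $\mathcal Y=\{\partial C_1,\dots,\partial C_r\}$ of Theorem A. Corollary C is the case of empty lists.

The original universal cork conjecture, for pairs of closed smooth structures, is not settled here. Corollary C does not cover twists along Seifert manifolds with $b_1>0$.

### Method

The starting point is Tange's idea: the effect of a modification made behind a fixed 3-manifold $Y$ is controlled by the reduced Floer homology of $Y$, which is finite-dimensional. Tange uses this to count the invariants obtainable from one embedding. When the embedding varies, that count is unavailable. But finite-dimensionality still forces a fixed power of $U$ to annihilate the effect, whatever the embedding. We therefore construct diffeomorphisms whose invariants survive arbitrarily high powers of $U$.

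Morgan and Szabó [MS] used high-dimensional moduli spaces in a similar way to bound the complexity of $h$-cobordisms; see also Ladu [La2]. Our examples are products of two reflections in homologous spheres, in the style of Ruberman [Ru]. We detect them by wall-crossing alone.

## 2. The invariants

### 2.1. One-parameter invariants when $b^+=2$

Let $X$ be closed and simply connected with $b^+(X)=2$. Identify spin$^c$ structures with characteristic classes $c\in H^2(X;\mathbb Z)$, and put
$$\operatorname{ind}(c)=\frac{c^2-\sigma(X)}8 .$$
The Seiberg–Witten moduli space has expected dimension $2\operatorname{ind}(c)-3$. Let $\mathcal S$ be the set of classes of index one, for which this dimension is $-1$.

Let $\Pi$ be the space of pairs consisting of a metric and a self-dual perturbation. Diffeomorphisms act on $\Pi$ and on cohomology by push-forward.

Call a point of $\Pi$ *generic* if it admits no solution for any $c\in\mathcal S$. Call a path $\gamma$ between generic points *generic* if, for every $c\in\mathcal S$, its parametrized moduli space is regular and contains no reducibles. Such points and paths exist because $\mathcal S$ is countable.

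For a generic path these moduli spaces are finite. Let $N(\gamma,c)\in\mathbb Z/2$ be their cardinalities mod 2. The count is additive under concatenation, is unchanged by reversal, and satisfies
$$N(h\gamma,hc)=N(\gamma,c)\qquad\text{for } h\in\mathrm{Diff}(X).\tag{1}$$
By the usual a priori estimates, a fixed path has solutions for only finitely many $c\in\mathcal S$.

Set
$$\mathcal H=\{(H,y): H\subset H^2(X;\mathbb R)\text{ a positive definite 2-plane},\ y\in H\}.$$
This is a rank-two vector bundle over a contractible manifold, so it is contractible. There is an equivariant period map $\pi:\Pi\to\mathcal H$, which records the self-dual harmonic forms and the harmonic part of the perturbation. We normalize it so that reducibles for $c$ occur exactly over the *wall*
$$\mathcal W_c=\{(H,y):y=\operatorname{pr}_Hc\}.$$

Each wall is a closed submanifold of codimension two. The walls with $c\in\mathcal S$ form a locally finite family. Indeed, on a compact subset of $\mathcal H$, the equation $y=\operatorname{pr}_Hc$ bounds the positive part of $c$. Since $c^2$ is fixed, it also bounds the negative part.

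Suppose $f\in\mathrm{Diff}(X)$ acts trivially on homology, and let $\gamma$ be a generic path from a point $\xi$ to $f\xi$. Then $\pi\gamma$ is a loop, so it has a linking number with each wall. We use two standard facts.

**(S1)** Choose $\gamma$ with $\operatorname{lk}(\pi\gamma,\mathcal W_c)=0$. The signed count of solutions along $\gamma$ defines a homomorphism
$$SW(\,\cdot\,,c):T(X)\to\mathbb Z.$$
It is the family invariant of the mapping torus in the constant, or canonical, chamber [Ru, LL, BT; Lin, §2].

**(S2)** For any generic $\gamma$ from $\xi$ to $f\xi$,
$$SW(f,c)\equiv N(\gamma,c)+\operatorname{lk}(\pi\gamma,\mathcal W_c)\pmod2 .$$
This is the family wall-crossing formula [LL; BK, §5]. When $b_1=0$ and $\operatorname{ind}(c)=1$, winding once around the wall changes the count by $\pm1$.

For fixed $f$, only finitely many of the integers $SW(f,c)$ are nonzero. To see this, fix $\gamma$ and a compact singular disc bounded by $\pi\gamma$. For all but finitely many $c$, the disc misses $\mathcal W_c$ and there are no solutions along $\gamma$.

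### 2.2. Invariants of index $k$

Fix a ball $D\subset M_n$. Since $M_n$ is simply connected and not spin, its oriented frame bundle is simply connected. The fibration obtained by restricting diffeomorphisms to $D$ therefore gives
$$\pi_0\mathrm{Diff}(M_n\text{ rel }D)\cong\pi_0\mathrm{Diff}(M_n).$$

Fix $k\ge1$, and blow up inside $D$ to form
$$X=M_n\#(k-1)\overline{\mathbb{CP}}{}^2,$$
with exceptional classes $E_1,\dots,E_{k-1}$. By the isomorphism above, $f\mapsto f\#\mathrm{id}$ is a well-defined homomorphism $T(M_n)\to T(X)$.

Let $\mathcal C_k$ be the set of characteristic classes of index $k$ on $M_n$. For $c\in\mathcal C_k$, the class
$$\hat c=c+3(E_1+\dots+E_{k-1})$$
has index one on $X$. Define $\Phi_c(f)=SW(f\#\mathrm{id},\hat c)$. These invariants assemble into a homomorphism
$$\Phi^k=(\Phi_c)_{c\in\mathcal C_k}:T(M_n)\longrightarrow\bigoplus_{\mathcal C_k}\mathbb Z .$$

## 3. Nonvanishing

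**Proposition 1.** If $n\ge8k+3$, the image of $\Phi^k$ is free abelian of infinite rank. Moreover, $\Phi^k(f)\ne0$ for some $f$ supported in a compact contractible submanifold.

Write
$$M_n=R\#(S^2\times S^2),\qquad R=\mathbb{CP}^2\#(n-1)\overline{\mathbb{CP}}{}^2 .$$
Let $h,e_1,\dots,e_{n-1}$ be the standard basis of $\Lambda=H^2(R;\mathbb Z)$. The class
$$c_0=(2k+1)h+(2k-1)e_1+e_2+\dots+e_{n-1}$$
is characteristic on $M_n$. It satisfies $c_0^2=8k+2-n<0$ and has index $k$. Put $s=-c_0^2$.

### Step 1. A hyperbolic isometry of $\Lambda$

The lattice $c_0^\perp\subset\Lambda$ is indefinite. Choose orthogonal $z_0,z_1\in c_0^\perp$ with $z_0^2>0>z_1^2$, and put
$$a=sz_0^2,\qquad b=-sz_1^2,\qquad z=4bz_0+z_1,\qquad r=z^2 .$$
Then $rs=b(16ab-1)>0$. The two factors are coprime and the second is $3$ mod $4$, so $rs$ is not a square.

Choose positive integers $u,w$ solving Pell's equation $u^2-rsw^2=1$. The formulas
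$$z\mapsto uz+wr\,c_0,\qquad c_0\mapsto ws\,z+uc_0$$
define an isometry of $L=\mathbb Zz\oplus\mathbb Zc_0$. Extend it by the identity on $L^\perp$. It permutes the finitely many lattices lying between $L\oplus L^\perp$ and its dual. Hence some positive power $A$ preserves $\Lambda$.

On $L\otimes\mathbb R$, the map $A$ is a hyperbolic rotation through some $\ell>0$. Set
$$\omega(x)=\cosh(\ell x)\frac z{\sqrt r}+\sinh(\ell x)\frac{c_0}{\sqrt s},\qquad c_j=A^jc_0\quad(j\in\mathbb Z).$$
Then $\omega(x)^2=1$ and $A\omega(x)=\omega(x+1)$, and
$$c_j\cdot\omega(x)=-\sqrt s\,\sinh\bigl(\ell(x-j)\bigr).\tag{2}$$
In particular, the $c_j$ are distinct elements of $\mathcal C_k$.

### Step 2. The diffeomorphism

Wall's theorem [Wa] says that if $R$ is closed, simply connected and indefinite, then every isometry of $H^2(R\#(S^2\times S^2);\mathbb Z)$ is induced by a diffeomorphism. Let $\alpha$ induce $A\oplus\mathrm{id}$. We denote this isometry also by $A$.

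Let $S$ be the diagonal sphere in the $S^2\times S^2$ summand, and let $v$ be its class, so $v^2=2$. Let $\rho$ be the standard reflection supported in a tubular neighbourhood of $S$. It is the Picard–Lefschetz twist for the opposite ambient orientation, and it induces
$$B(x)=x-(x\cdot v)v .$$

We may assume that $\alpha$ and $\rho$ fix $D$ pointwise. Since $A$ and $B$ commute,
$$f=\alpha\rho\alpha^{-1}\rho^{-1}$$
defines an element of $T(M_n)$. Extend $\alpha$ and $\rho$ by the identity to $X$. Then
$$A\hat c_j=\hat c_{j+1},\qquad B\hat c_j=\hat c_j .$$

### Step 3. The sum of the invariants is odd

We claim that
$$\sum_{j\in\mathbb Z}\Phi_{c_j}(f)\equiv1\pmod2.\tag{3}$$

Choose a generic $\xi\in\Pi$, a generic path $\mu$ from $\xi$ to $\alpha\xi$, and a generic path $\nu$ from $\xi$ to $\rho\xi$. With bars denoting reversal, the concatenation
$$\Gamma=\overline{\rho\mu}*\bar\nu*\mu*\alpha\nu$$
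runs from $\rho\alpha\xi$ to $\alpha\rho\xi=f(\rho\alpha\xi)$.

Both $\alpha$ and $\rho$ permute the $\hat c_j$. By (1), the contributions of $\mu$ and $\rho\mu$ to the finite sum $\sum_jN(\Gamma,\hat c_j)$ cancel. So do those of $\nu$ and $\alpha\nu$. Thus (S2) gives
$$\sum_j\Phi_{c_j}(f)\equiv\lambda(\pi\Gamma)\pmod 2,\qquad\text{where }\ \lambda(\zeta)=\sum_j\operatorname{lk}(\zeta,\mathcal W_{\hat c_j})\bmod2 .$$
The function $\lambda$ is defined on 1-cycles in $\mathcal H^\circ=\mathcal H\setminus\bigcup_j\mathcal W_{\hat c_j}$. It is additive and invariant under $A$ and $B$.

Given a point $o\in\mathcal H^\circ$ and paths $\mu_0$ from $o$ to $Ao$ and $\nu_0$ from $o$ to $Bo$ in $\mathcal H^\circ$, form the cycle
$$\square=\mu_0+A\nu_0-B\mu_0-\nu_0 .$$
The cycle $\pi\Gamma$ has this form. The value $\lambda(\square)$ does not depend on the choices:

- Changing $\mu_0$ with its endpoints fixed changes $\square$ by $\zeta-B\zeta$ for a cycle $\zeta$. Changing $\nu_0$ changes it by $A\zeta-\zeta$. Neither affects $\lambda$.
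- The space $\mathcal H^\circ$ is connected. If $e$ is a path in it from $o'$ to $o$, replace $\mu_0,\nu_0$ by $e+\mu_0-Ae$ and $e+\nu_0-Be$. Since $AB=BA$, this leaves $\square$ unchanged.

We may therefore compute $\lambda(\square)$ from the boundary of the rectangle
$$Q(x,t)=\bigl(\operatorname{span}(\omega(x),v),\ tv\bigr),\qquad |x|\le\tfrac12,\quad|t|\le1 .$$
Its boundary has the required form, because $AQ(-\frac12,t)=Q(\frac12,t)$ and $BQ(x,1)=Q(x,-1)$.

Since $\hat c_j\cdot v=0$, equation (2) shows that at the point $(H,y)=Q(x,t)$,
$$y-\operatorname{pr}_H\hat c_j=tv+\sqrt s\,\sinh\bigl(\ell(x-j)\bigr)\,\omega(x).$$
On the rectangle this vanishes only for $j=0$ and $(x,t)=(0,0)$, and that zero is transverse. Hence $\lambda(\square)=1$, which proves (3).

So $\Phi_{c_j}(f)$ is odd for some $j$. By naturality, $\Phi_{c_{j+i}}(\alpha^if\alpha^{-i})$ is odd for every $i$. The image of $\Phi^k$ is therefore not contained in any finite set of coordinates, and so it is not finitely generated. As a subgroup of a free abelian group, it is free.

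### Step 4. The class $f$ has a contractible support

The spheres $S$ and $\alpha(S)$ are homologous. Their class is not characteristic, since $v\cdot h=0$ and $h^2=1$. Their complements are simply connected, since each meets another sphere transversely in one point.

By [AKMRS], homologous non-characteristic surfaces of equal genus with simply connected complements become isotopic after one connected sum with $S^2\times S^2$. This applies to $S$ and $\alpha(S)$.

The isotopy class of an oriented sphere determines that of its parametrized tubular neighbourhood, because $\mathrm{Diff}^+(S^2)$ and $\mathrm{Map}(S^2,SO(2))$ are connected. Hence $\rho$ and $\alpha\rho\alpha^{-1}$ become isotopic in $M_n\#(S^2\times S^2)$, and $f$ becomes trivial there. By [KMPW, Theorem 1.1], $f$ is supported in a compact contractible submanifold of $M_n$. This proves Proposition 1. ∎

## 4. Vanishing

### 4.1. Floer homology

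We use monopole Floer homology with rational coefficients [KM]. Let $Y$ be a closed connected 3-manifold with a torsion spin$^c$ structure $\mathfrak t$. Then $\widehat{HM}(Y,\mathfrak t)$ is a graded $\mathbb Q[U]$-module, with $\deg U=-2$. The submodule
$$HM_{\rm red}(Y,\mathfrak t)=\ker\bigl(p_*:\widehat{HM}(Y,\mathfrak t)\to\overline{HM}(Y,\mathfrak t)\bigr)$$
is finite-dimensional. Hence there is a least integer $\operatorname{ord}(Y)\ge0$ such that
$$U^{\operatorname{ord}(Y)}HM_{\rm red}(Y,\mathfrak t)=0\quad\text{for every torsion }\mathfrak t .$$

If $Y$ is a rational homology sphere, then $\widehat{HM}/HM_{\rm red}\cong\mathbb Q[U]$. Let $m=m(Y,\mathfrak t)$ be the degree of its generator. Call a degree *even* or *odd* according to its difference from $m$. Every element of odd degree lies in $HM_{\rm red}$.

Every Seifert sphere has an orientation in which it bounds a negative definite star-shaped plumbing. Call such an orientation *standard*.

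**Lemma 2.** Let $\Sigma$ be a Seifert sphere with a standard orientation, and let $\mathfrak t$ be any spin$^c$ structure.

(a) $\widehat{HM}(\Sigma,\mathfrak t)$ vanishes in odd degrees.

(b) $HM_{\rm red}(-\Sigma,\mathfrak t)$ is supported in the degrees $m(-\Sigma,\mathfrak t)+1+2j$ with $j\ge0$.

*Proof.* By [KLT], $\widehat{HM}$ and $HF^-$ are isomorphic as relatively graded modules, so we may work in Heegaard Floer homology.

The plumbing can be chosen with at most one bad vertex. By [OS, Theorem 1.2 and Corollaries 1.4–1.5], $HF^+(-\Sigma,\mathfrak t)$ is then supported in the degrees $d+2j$, $j\ge0$, where $d=d(-\Sigma,\mathfrak t)$ is the correction term.

The group $HF^-(\Sigma,\mathfrak t)$ is dual to $HF^+(-\Sigma,\mathfrak t)$, so it lies in a single parity. This gives (a). For (b), we have $m(-\Sigma,\mathfrak t)=d-2$, and the connecting isomorphism $HF^+_{\rm red}\to HF^-_{\rm red}$ has degree $-1$. ∎

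### 4.2. The gluing formula

Let $W\subset M_n$ be a compact connected codimension-zero submanifold with connected nonempty boundary $Y$. We consider three types:

- **Type 0:** $Y$ is a rational homology sphere and $b^+(W)=0$.
- **Type 1:** $Y$ is a rational homology sphere and $b^+(W)=1$.
- **Null type:** $W$ is simply connected and $H_2(W)\to H_2(M_n)$ is zero.

Let $g$ be a diffeomorphism of $M_n$ that acts trivially on homology and has support in the interior of $W$. After conjugating by a diffeomorphism isotopic to the identity, we may assume $W\cap D=\emptyset$. Write
$$M_n=W\cup_YZ,\qquad X=W\cup_YZ',\qquad Z'=Z\#(k-1)\overline{\mathbb{CP}}{}^2 .$$
Fix $c\in\mathcal C_k$, and let $\mathfrak t$ be its restriction to $Y$.

We first check the topological conditions needed for gluing. Since $H^1(X)=0$, the class $\hat c$ determines a unique family spin$^c$ structure $\tilde{\mathfrak s}$ on the mapping torus of $g\#\mathrm{id}$.

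In types 0 and 1, Mayer–Vietoris gives $b_1(W)=b_1(Z)=0$ and $b^+(Z)=2-b^+(W)$. It also shows that $H_2(W)\to H_2(M_n)$ is injective and that $H_1(Y)\to H_1(W)$ is onto. So $g$ acts trivially on $H_*(W)$. Since $H^1(Z')=0$, the structure $\tilde{\mathfrak s}$ is a pull-back over $S^1\times Z'$.

In the null type, the restriction $H^2(M_n)\to H^2(W)$ is zero. Hence $c|_W=0$, the map $H_2(Z)\to H_2(M_n)$ is onto, and $b^+(Z)=2$. The intersection form of $W$ vanishes, so $H_2(Y)\to H_2(W)$ is onto and $g$ acts trivially on $H_*(W)$.

In this type too, $\tilde{\mathfrak s}$ is a pull-back over $S^1\times Z'$. Indeed, any loop in $Z'$ is homologous to a loop $\kappa\subset Y$, which bounds a 2-chain $F$ in $W$. In the mapping torus, $S^1\times\kappa$ is homologous to $\pm(gF-F)$. This is a cycle in $W$, so it is null-homologous in $X$. Thus $c_1(\tilde{\mathfrak s})$ has no component in the torsion-free group $H^1(S^1)\otimes H^1(Z')$.

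In all three types, $\mathfrak t$ is torsion and $H_2(Y)\to H_2(X)$ is zero. Consequently $\tilde{\mathfrak s}$ is determined by its restrictions to the two sides.

We now state the results that we quote.

**(G1)** [Lin, §4] The mapping torus of $g|_W$, with a fixed ball removed from each fibre, is a family of cobordisms from $S^3$ to $Y$. Applying its cobordism map to the generator of $\widehat{HM}(S^3)$ gives a class
$$\delta\in\widehat{HM}(Y,\mathfrak t).$$
Its degree is one more than the degree in which the ordinary relative invariant $x_W$ of $(W,c|_W)$ lies. The class $p_*\delta$ is computed by counting isolated points of the parametrized moduli spaces of reducible solutions.

**(G2)** [Lin, Theorem L(1),(2)] If $b^+(Z')>1$, or if $b^+(X)>b^+(Z')=1$, then the invariant in the canonical chamber is
$$\Phi_c(g)=\langle\delta,\psi_{Z'}\rangle .$$
Here $\psi_{Z'}$ is the relative invariant of $(Z',\hat c|_{Z'})$ in Floer cohomology, defined by the map $\overrightarrow{HM}$. When $b^+(Z')=1$, either chamber may be used. In general Lin's formula sums over the family spin$^c$ structures with the given restrictions. We have just checked that there is only one.

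**(G3)** [KM, §§3.5, 39.3] If $b^+(Z)=2$, the blow-up formula and the composition law give
$$\langle\delta,\psi_{Z'}\rangle=\pm\langle U^{k-1}\delta,\psi_Z\rangle .$$
Each blow-up with first Chern class $3E_i$ contributes one factor of $U$.

**(G4)** [KM, §§25.4, 39.1] If $Y$ is a rational homology sphere and $b_1(W)=0$, the degree of $x_W$ has the parity of $b^+(W)$. If also $b^+(W)=0$, then $p_*x_W\ne0$, and so $\deg x_W\le m$.

**Lemma 3.** In all three types, $\delta\in HM_{\rm red}(Y,\mathfrak t)$.

*Proof.* In type 0, the degree of $\delta$ is odd by (G1) and (G4), and this suffices.

In type 1, attach cylindrical ends to the fibres. Their $L^2$ self-dual harmonic forms form a real line bundle over $S^1$. It is trivial, because $g$ acts trivially on cohomology. Perturb the equations by a large multiple of a nowhere-zero section, cut off along the end. Then no fibre has a reducible solution, so $p_*\delta=0$ by (G1).

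In the null type, let $\mathbb T$ be the torus of flat spin$^c$ connections on $(Y,\mathfrak t)$, where flat refers to the determinant connection. Since $W$ is simply connected and $c|_W=0$, there is a unique flat spin$^c$ connection $\mathsf A_0$ on $W$ up to gauge. Let $q\in\mathbb T$ be its restriction.

As in [KM, §35.1], choose a perturbation on $Y$ whose restriction to the reducible locus is the pull-back, under harmonic projection, of a Morse function $\varphi$ on $\mathbb T$. Choose $\varphi$ to have a local minimum at $q$. Turn the perturbation on along the end $[0,\infty)\times Y$ with a cutoff function $\beta(t)$ that vanishes near $t=0$.

Let $\mathsf A$ be a reducible solution on any fibre, in temporal gauge on the end. Let $y(t)\in\mathbb T$ be the harmonic projection of its restriction to $\{t\}\times Y$. Then
$$\dot y=-\beta\operatorname{grad}\varphi(y).$$
On the end, add to $\mathsf A$ the slicewise harmonic 1-form $\int_0^t\beta\operatorname{grad}\varphi(y)\,dt'$. The resulting connection has $L^2$ anti-self-dual determinant curvature.

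The $L^2$ harmonic 2-forms are identified with the image of $H^2(W,Y;\mathbb R)\to H^2(W;\mathbb R)$, which is zero. So the new connection is flat, and it is gauge equivalent to $\mathsf A_0$. Therefore $y(0)=q$, the path $y$ is constant, and $\mathsf A$ is itself gauge equivalent to $\mathsf A_0$.

No downward flow line of $\varphi$ leaves $q$. Thus the reducible moduli spaces, including broken solutions, are empty unless their limiting critical point lies over $q$. By compactness, this remains true after the small further perturbation needed for transversality.

For a critical point over $q$, the expected dimension on one fibre is a sum of two terms. The abelian equation contributes
$$b_1(W)-b^+(W)-\operatorname{index}_q\varphi=0 .$$
The projectivized kernel of the complex Dirac operator contributes an even number. The parametrized moduli spaces therefore have odd expected dimension, and there are no isolated points to count. Hence $p_*\delta=0$. ∎

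### 4.3. The vanishing results

**Proposition 4.** Suppose $g\in T(M_n)$ is supported in a submanifold $W$ of type 0 or of null type. If $k>\operatorname{ord}(\partial W)$, then $\Phi^k(g)=0$.

*Proof.* By Lemma 3, $U^{k-1}\delta=0$ for every $c\in\mathcal C_k$. Since $b^+(Z)=2$, (G2) and (G3) give $\Phi_c(g)=0$. ∎

This bound depends only on $\partial W$. It is independent of $g$, of $n$, and of the embedding. For Seifert spheres there is a bound that is also independent of the boundary.

**Proposition 5.** Let $k\ge2$. Then $\Phi^k$ vanishes on:

(a) every Torelli class supported in a type 0 submanifold whose boundary is a Seifert sphere;

(b) every Dehn twist along a Seifert sphere.

*Proof.* Let $\Sigma$ denote the Seifert sphere with a standard orientation.

(a) By (G1) and (G4), $\delta$ has odd degree at most $m+1$. If $\partial W=\Sigma$, then $\delta=0$ by Lemma 2(a). If $\partial W=-\Sigma$, then $U\delta$ is an element of $HM_{\rm red}$ of degree at most $m-1$, so $U\delta=0$ by Lemma 2(b). In both cases, (G2) and (G3) give $\Phi_c(g)=0$.

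(b) The hypersurface $\Sigma$ separates $M_n$ into pieces $W_+$ and $W_-$ with
$$\partial W_\pm=\pm\Sigma,\qquad b^+(W_+)+b^+(W_-)=2 .$$
By sliding the collar, the twist can be supported in either piece. If one piece has $b^+=0$, apply (a).

Otherwise, support the twist in $W_-$, which has type 1. Then $\delta$ has even degree by (G1) and (G4), and it lies in $HM_{\rm red}(-\Sigma,\mathfrak t)$ by Lemma 3. Lemma 2(b) gives $\delta=0$. Hence $\Phi_c$ vanishes on the twist by (G2). ∎

## 5. Proof of Theorem A

We use one more result of Krushkal, Mukherjee, Powell and Warren [KMPW, Theorems 1.4 and 2.5]. If $(P,g)$ is a model, then $g$ is smoothly isotopic rel boundary to a diffeomorphism supported in a compact codimension-zero submanifold $\mathcal B\subset P$ with two properties: $\mathcal B$ is homotopy equivalent to a wedge of 2-spheres, and its inclusion into $P$ is null-homotopic.

Fix such a $\mathcal B$ for each member of $\mathcal P$. It is simply connected, and its boundary is connected because $H_3(\mathcal B)=0$. For every embedding $P\hookrightarrow M_n$, the image of $\mathcal B$ is therefore of null type, and it supports the implant.

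Choose $k\ge2$ greater than the finitely many numbers
$$\operatorname{ord}(\pm\partial\mathcal B)\quad\text{for the chosen }\mathcal B,\qquad\operatorname{ord}(\pm Y)\quad\text{for }Y\in\mathcal Y .$$
Let $n\ge8k+3$.

By Propositions 4 and 5, $\Phi^k$ vanishes on all the generators of $G_n$. It therefore descends to $T(M_n)/G_n$. By Proposition 1, its image is isomorphic to $\mathbb Z^\infty$, and it is nonzero on a class $f$ with contractible support. The image is torsion-free, so $f$ has infinite order in the quotient.

If $\mathcal P$ and $\mathcal Y$ are empty, we may take $k=2$, which gives $n\ge19$. ∎
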